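\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem*{Question}{Question}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}
\def\cT{{\mathcal T}}\def\cZ{{\mathcal Z}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{Smooth models of aperiodic systems in arbitrary dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an aperiodic homeomorphism of a compact metric space is conjugate to a subsystem of a $\cC^r$ diffeomorphism, $1<r<\infty$, if and only if the space has finite dimension and the homeomorphism has a symbolic extension.
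This is a converse to the theorem of Luo and Yang that settled the Downarowicz-Newhouse conjecture.
For $\cC^1$ diffeomorphisms, and for every non-H\"older modulus of continuity of the derivative, the criterion is finite dimension and finite entropy.
The proof constructs an orbit operator whose small singular values are placed in advance.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper a \emph{system} $(X,T)$ is a homeomorphism $T$ of a compact metric space $X$. It is \emph{aperiodic} if it has no periodic point, as is the case for every infinite minimal system.
It \emph{embeds} in a map $f:M\to M$ if $\iota\circ T=f\circ\iota$ for some continuous injection $\iota:X\to M$.
A \emph{symbolic extension} of $(X,T)$ is a factor map $\pi:(\Sigma,\sigma)\to(X,T)$ from a two-sided subshift over a finite alphabet.

Smoothness restricts the topological dynamics of a map. The classical restriction, going back to Kushnirenko \cite{Kus65}, is that a $\cC^1$ map of a closed manifold has finite entropy.
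The theory of symbolic extensions \cite{BFF02,BD04} suggested a second one. Some systems of finite entropy have no symbolic extension \cite[Example 3.1]{BFF02}. Downarowicz-Newhouse \cite{DN05} found such systems among $\cC^1$ diffeomorphisms and conjectured that none is $\cC^2$.
After work in dimensions at most three by Downarowicz-Maass \cite{DM09}, Burguet \cite{Bur11} and Burguet-Liao \cite{BL21}, Luo-Yang \cite[Theorem A]{LY26} proved that \emph{every $\cC^{1,\alpha}$ map of a closed manifold has a symbolic extension}.

Both restrictions pass to subsystems. It remains to know whether the list is complete.

\begin{Question}
Which systems embed in a differentiable map of a closed manifold? At exactly which regularity do symbolic extensions become necessary?
\end{Question}

Subshifts embed in horseshoes. Lin-Tian \cite{LT26} used this to realize all bounded affine upper semi-continuous entropy functions on minimal Cantor sets of smooth diffeomorphisms.
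Boro\'nski-Kupka-Oprocha \cite{BKO19} embedded every minimal Cantor system in the line with pointwise vanishing derivative, a condition that does not provide a $\cC^1$ extension.
For spaces of arbitrary finite dimension, Jaworski's theorem embeds every aperiodic system in the shift on $[0,1]^{\ZZ}$ (see \cite{Gut15}), but this model is infinite-dimensional.

Our main result answers the first question for all aperiodic systems and all finite orders of smoothness greater than one. The space $X$ may be connected, for instance a manifold, and no expansiveness is assumed.

\begin{theoremalph}\label{Thm:A}
For an aperiodic system $(X,T)$, the following are equivalent.
\begin{enumerate}
\item[(1)] $(X,T)$ embeds in a $\cC^{1,\alpha}$ map of a closed manifold, for some $\alpha\in(0,1]$.
\item[(2)] $X$ has finite covering dimension and $(X,T)$ has a symbolic extension.
\item[(3)] For every integer $r\geq2$ there is $m_r$ such that $(X,T)$ embeds in a volume-preserving $\cC^r$ diffeomorphism of every closed Riemannian manifold of dimension at least $m_r$.
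\end{enumerate}
\end{theoremalph}

The implication (1)$\Rightarrow$(2) is the theorem of Luo-Yang. Our contribution is (2)$\Rightarrow$(3).

Systems of zero entropy, and uniquely ergodic systems of finite entropy, have symbolic extensions \cite{BFF02,BD04}. So every minimal homeomorphism of a closed manifold of positive dimension with one of these properties is the restriction of a $\cC^r$ diffeomorphism to a topologically embedded copy of that manifold.
This includes the strictly ergodic homeomorphisms of $\mathbb T^2$ with finite positive entropy \cite{BCL07}, which are not conjugate to any $\cC^{1,\alpha}$ surface diffeomorphism \cite{Kat80}.

A \emph{modulus} is a continuous increasing concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. It is \emph{H\"older} if $\omega(t)=O(t^\alpha)$ as $t\to0$ for some $\alpha>0$. A map is $\cC^{1,\omega}$ if its derivative has modulus of continuity $O(\omega)$.

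\begin{theoremalph}\label{Thm:B}
Let $\omega$ be a modulus that is not H\"older. For an aperiodic system $(X,T)$, the following are equivalent.
\begin{enumerate}
\item[(1)] $(X,T)$ embeds in a $\cC^1$ map of a closed manifold.
\item[(2)] $X$ has finite covering dimension and $h_{\rm top}(T)<\infty$.
\item[(3)] $(X,T)$ embeds in a volume-preserving $\cC^{1,\omega}$ diffeomorphism of every closed Riemannian manifold of sufficiently large dimension.
\end{enumerate}
\end{theoremalph}

Theorem \ref{Thm:B} applies to the product of \cite[Example 3.1]{BFF02} with an odometer, which has no symbolic extension. Together with \cite{LY26}, this answers the second question: \emph{all $\cC^{1,\omega}$ maps of closed manifolds have symbolic extensions if and only if $\omega$ is H\"older}.

Aperiodicity cannot be dropped from either theorem, by an argument of Shub-Sullivan \cite{SS74}. Take infinitely many cycles of each prime length and compactify their union by one fixed point. This system has dimension and entropy zero. Suppose that it embeds in a $\cC^1$ map $f$, with derivative $A$ at the fixed point. For points $x$ of prime period $p$ tending to the fixed point,
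$$0=f^p(x)-x=(I+A+\dots+A^{p-1})(f(x)-x)+o(|f(x)-x|).$$
So $A$ has a primitive $p$-th root of unity as an eigenvalue for every prime $p$, which is impossible.
We also note that our dimension $m_r$ depends on $r$, and that we make no claim about $\cC^\infty$ models.

Both theorems follow from an embedding into maps of H\'enon type.

\begin{theoremalph}\label{Thm:C}
Let $(X,T)$ be aperiodic and finite-dimensional. Assume one of the following:
\begin{itemize}
\item[{\rm(I)}] $(X,T)$ has a symbolic extension, $R\geq1$ is an integer, and $\omega(t)=t^R$;
\item[{\rm(II)}] $h_{\rm top}(T)<\infty$, $R=1$, and $\omega$ is a modulus that is not H\"older.
\end{itemize}
Then, for some $m$, the system embeds in a map of $\CC^{3m}$ of the form
$$F(v,u,z)=\big(u,\;G(u,z)-v,\;\Lambda z+u\big).$$
Here $\Lambda$ is a diagonal matrix with $|\det\Lambda|=1$, and $G$ is of class $\cC^R$ in case {\rm(I)} and $\cC^{1,\omega}$ in case {\rm(II)}.
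\end{theoremalph}

\begin{proof}[Proof of Theorems \ref{Thm:A} and \ref{Thm:B}]
In both theorems (3)$\Rightarrow$(1) is clear, and (1)$\Rightarrow$(2) follows from the two restrictions recalled above. Assume (2) and take $F$ from Theorem \ref{Thm:C}. We may add real coordinates on which $F$ acts trivially.

The map $F$ is the composition of $(v,u,z)\mapsto(v-G(u,z),u,z)$ with a real linear map of determinant one. Hence it is a finite composition of shears which, after reordering the real coordinates, read $(p,q,y)\mapsto(p+g(q,y),q,y)$ with $p,q\in\RR$.
Let $\mathcal H(p,q)$ be smooth, compactly supported and equal to $q$ on a large square, and let $\varphi_s$ be its Hamiltonian flow. Cut off $g$ outside a large ball. The map
\begin{equation}\label{eq:shear}
(p,q,y)\longmapsto\big(\varphi_{g(\mathcal H(p,q),y)}(p,q),\,y\big)
\end{equation}
has compact support, is as regular as $g$, and agrees with the shear on any prescribed bounded set. Since the flow preserves $\mathcal H$, this map preserves volume, and replacing $g$ by $-g$ gives its inverse.

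So $(X,T)$ embeds in a compactly supported volume-preserving diffeomorphism of Euclidean space. Conjugate it by a homothety and place it in a volume-preserving chart.
\end{proof}

If volume preservation is given up, the model need not add any dynamics of its own.

\begin{theoremalph}\label{Thm:D}
Under the assumptions of Theorem \ref{Thm:C}, the system embeds in a diffeomorphism of a sphere, of the same class as $G$, whose non-wandering set is contained in the union of the image of $X$ and two fixed points.
\end{theoremalph}

We now describe the proof of Theorem \ref{Thm:C}. We look for an embedding $\iota$ that solves a linear difference equation along orbits, with coefficients and right-hand side that vary much less than $\iota$ does. Whitney's extension theorem then turns the equation into a smooth map.
A solution can be much larger than the right-hand side only if the operator has small singular values. Luo-Yang count the small singular values of a given orbit operator in order to bound entropy. We reverse their idea: the symbolic extension tells us where to create small singular values, and guarantees that there is room for all of them.

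Positive dimension causes a further difficulty. On a connected space the coefficients undergo arbitrarily small changes, and $\iota$ must magnify every one of them, as in Whitney's example of a function that is critical along an arc but not constant on it \cite{Whi35}. We arrange that such changes occur at only a bounded number of times in a long orbit segment. They then carry little information. This information is written at rare times into coordinates on which $\Lambda$ acts by rotation, and is erased later.

Section \ref{SEC:2} contains the tools from dimension theory. Section \ref{SEC:3} codes orbits by continuous functions, and Section \ref{SEC:4} constructs the operator. Theorems \ref{Thm:C} and \ref{Thm:D} are proved in Sections \ref{SEC:5} and \ref{SEC:6}.

\section{Preliminaries on dimension and markers}\label{SEC:2}

From now on $(X,T)$, $\omega$ and $R$ are as in Theorem \ref{Thm:C}. In both cases $\omega(t)\geq t^R$ on $[0,1]$ and $\omega(2t)\leq2^R\omega(t)$. Logarithms and entropies are in base $2$. The letters $C,c$ in estimates denote positive constants that do not depend on points, times or indices. Put
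$$D=\dim X,\qquad K=3(D+1),\qquad L_k=K^{k+1}.$$
A set $E$ is \emph{$N$-sparse} if $E\cap T^tE=\emptyset$ for $0<|t|\leq N$. A compact $N$-sparse set has an $N$-sparse compact neighborhood. By aperiodicity this applies to single points.
For $E$ compact and $O\supset E$ open, $E\prec g\prec O$ means that $g:X\to[0,1]$ is continuous, equals $1$ on $E$ and vanishes off $O$.

The first lemma is a form of the general position arguments of Kulesza \cite{Kul95} and Lindenstrauss \cite{Lin95}.

\begin{Lemma}\label{Lem:round}
Let $g_1,\dots,g_m:X\to[0,1]$ be continuous and let $q\geq0$, $N\geq1$ be integers. There are continuous $g_i':X\to[0,1]$ such that for every $x$:
\begin{enumerate}
\item[(1)] $g_i'(x)$ lies in every interval $[n2^{-q},(n+1)2^{-q}]$, $n\in\ZZ$, that contains $g_i(x)$;
\item[(2)] $g_i'(T^tx)\notin2^{-q}\ZZ$ for at most $D$ pairs $(i,t)$ with $|t|\leq N$.
\end{enumerate}
\end{Lemma}
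We call $(g_i')$ a \emph{$(q,N)$-rounding} of $(g_i)$. By (1), values in $2^{-q}\ZZ$ are unchanged.

\begin{proof}
Cover $X$ by finitely many compact $2N$-sparse sets. Fix one of them, $B$, together with distinct pairs $(i_0,t_0),\dots,(i_D,t_D)$ with $|t_s|\leq N$ and a vector $v\in\RR^{D+1}$. Consider the tuples $(h_i)\in C(X,\RR)^m$ for which $x\mapsto(h_{i_s}(T^{t_s}x))_{s}$ omits $v$ on $B$. They form an open set. This set is dense, because a map from a compact space of dimension at most $D$ to $\RR^{D+1}$ can be approximated by maps omitting $v$ \cite[Chapter VI]{HW41}, and the $D+1$ components can be perturbed independently by sparseness and Tietze's theorem.

Hence there are $h_i$ with $|h_i-2^qg_i|<1/8$ such that, for each $x$, at most $D$ of the numbers $h_i(T^tx)$, $|t|\leq N$, lie in $\ZZ+\frac12$. By compactness, at most $D$ of them lie within some fixed distance $\delta<1/8$ of $\ZZ+\frac12$. Let $\varphi$ be continuous, nondecreasing and equal to $n$ on $[n-\frac12+\delta,n+\frac12-\delta]$ for each $n\in\ZZ$. Take $g_i'=2^{-q}\varphi\circ h_i$.
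\end{proof}

The next lemma is a nested version of the tower lemma of Bonatti-Crovisier \cite{BC04}. We follow its proof as given in \cite{Gut15,Sza15}.

\begin{Lemma}\label{Lem:marker}
There are compact sets $E_k$ and open sets $U_k\supset E_k$, $k\geq1$, such that $\overline{U_{k+1}}\subset U_k$, the set $U_k$ is $K^k$-sparse, and every orbit visits $E_k$ during any $L_k$ consecutive times.
\end{Lemma}
\begin{proof}
Put $U_0=X$ and $N=K^k$. By induction every orbit visits $U_{k-1}$ during any $N$ consecutive times. So $X$ is covered by finitely many compact $KN$-sparse sets $B$, each with times
$$t_s\in[(3s+1)N,(3s+2)N),\qquad T^{t_s}B\subset U_{k-1}\qquad(0\leq s\leq D).$$
It suffices to enlarge a given compact $N$-sparse set $E\subset U_{k-1}$ to another such set that is visited by every point of $B$ during $[0,KN)$.

Lemma \ref{Lem:round} with $q=0$ gives an open set $O=\{g'>1/2\}\supset E$ such that $\overline O\subset U_{k-1}$ is $N$-sparse and every point visits $\partial O$ at most $D$ times during $[0,KN)$. Let $B'$ be the compact set of points of $B$ that avoid $O$ during $[0,KN)$. Each of them avoids $\overline O$ during one of the $D+1$ disjoint intervals $[t_s-N,t_s+N]$. This is an open condition, so $B'$ is a union of compact sets $B_s'$ on which it holds for the index $s$. The set $\overline O\cup\bigcup_sT^{t_s}B_s'$ is as required.

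After treating every $B$ we obtain $E_k$. Let $U_k$ be a small neighborhood of it.
\end{proof}

We fix these sets. The third lemma uses a random superimposed code, in the sense of \cite{KS64}.

\begin{Lemma}\label{Lem:hash}
There is $H=H(D)$ with the following property. For every finite open cover $O_1,O_2,\dots$ of $X$ there are pairs of disjoint compact sets $(X_p^0,X_p^1)$, $p\geq1$, such that: if no $O_n$ contains both $x$ and $y$, and $n$ is the largest index for which $O_n$ contains one of them, then $x\in X_p^1$ and $y\in X_p^0$ for some $p\leq H\log(2n)$.
\end{Lemma}
\begin{proof}
Shrink the cover to an open cover for which each set $I(x)=\{n:x\in O_n\}$ has at most $D+1$ elements. Choose independent fair bits $\xi_p(n)$. Let $I,I'\subset[1,n]$ be disjoint and nonempty, with at most $D+1$ elements each. The probability that no $p\leq H\log(2n)$ has $\xi_p=1$ on $I$ and $\xi_p=0$ on $I'$ is at most $(1-4^{-D-1})^{H\log(2n)-1}$. There are at most $n^{2D+2}$ pairs $(I,I')$, so for large $H$ these probabilities, summed over all $n,I,I'$, are less than one. Fix bits for which no failure occurs and put $X_p^e=\{x:\xi_p=e\text{ on }I(x)\}$.
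\end{proof}

Given an indexed family of functions and a point $x$, an \emph{entry} is a pair $(\beta,t)$ with $\beta$ in the family and $t\in\ZZ$. Its value is $\beta(T^tx)$. The \emph{pattern} of $x$ on a set of times is the set of nonzero entries at those times. Suppose that the family vanishes off an $N$-sparse set and has at most $2^m$ patterns at a single time. Cutting $[-n,n]$ into intervals of length $N$ gives
\begin{equation}\label{eq:count}
\log\#\{\text{patterns on }[-n,n]\}\leq\big(m+\log(2N)\big)(1+2n/N).
\end{equation}

\section{Coding orbits by continuous functions}\label{SEC:3}

\subsection{The use of entropy}

Choose a metric $\dist\leq1$ on $X$. Put $\dist_L(x,y)=\max_{0\leq t<L}\dist(T^tx,T^ty)$ and $\varepsilon_i=2^{-i}$.
In case (I), fix a symbolic extension $\pi:\Sigma\to X$ with alphabet $\cA$. For $i\in\ZZ$ and a finite interval $I$, define
$$f_i(x,I)=\log\#\big\{\xi|_I:\ \xi\in\Sigma,\ \dist(T^t\pi\xi,T^tx)\leq\varepsilon_i\text{ for all }t\in I\big\}.$$
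This number lies in $[0,|I|\log\#\cA]$, is nonincreasing in $i$ and is subadditive in $I$. Counting preimage words in this way is the idea behind the oracles of Boyle-Downarowicz \cite{BD04}.

\begin{Lemma}\label{Lem:cover}
There is $C_0$ such that, for every $i\geq0$ and every large $L$, the space $X$ has an open cover $O_1,\dots,O_m$ with $\log(2m)\leq C_0L$ in which no member contains two points with $\varepsilon_{i+1}<\dist_L(x,y)\leq\varepsilon_i$.
In case {\rm(I)} we may also require that, on a neighborhood of each $\overline{O_n}$,
\begin{equation}\label{eq:Gamma}
\log(2n)\leq\Gamma_i(x):=f_{i-2}(x,[0,L))-f_{i+5}(x,[0,L))+M_i,
\end{equation}
where $M_i$ does not depend on $L$.
\end{Lemma}
\begin{proof}
In case (II), use a minimal cover by open $\dist_L$-balls of radius $\varepsilon_{i+2}$.

In case (I), write $\varepsilon=\varepsilon_i$ and $f=f_{i+4}(\cdot,[0,L))$, and measure distances with $\dist_L$. Choose $y_1,y_2,\dots$ for as long as possible, so that $y_s$ maximizes $f$ among the points at distance at least $\varepsilon/4$ from all earlier ones. Color $y_s$ with the least positive integer not used for an earlier point within distance $2\varepsilon$.
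For $x\in X$, let $y(x)$ be the first $y_s$ at distance less than $\varepsilon/4$ from $x$, and let $n(x)$ be its color. Using open balls, put
$$O_n=\bigcup_{n(x)=n}B(y(x),\varepsilon/4)\cap B(x,\varepsilon/64).$$
Two points of $O_n$ are at distance less than $\varepsilon/2$ or more than $\varepsilon$.

Choose $s_0$ so that sequences agreeing on $[-s_0,s_0]$ have images less than $\varepsilon/8$ apart for $\dist$. A word of length $L$ is then counted in $f(y_s)$ for at most $(\#\cA)^{2s_0}$ indices $s$. There are at least $n(x)$ points $y_s$ within $2\varepsilon$ of $y(x)$ and not later than it, and each satisfies $f(y_s)\geq f(x)$. If $\dist_L(x,x')\leq\varepsilon/32$, all their words are counted in $f_{i-2}(x',[0,L))$, and $f_{i+5}(x',[0,L))\leq f(x)$. This gives \eqref{eq:Gamma} at $x'$, with $M_i=1+2s_0\log\#\cA$. The bound on $m=\max n(x)$ follows.
\end{proof}

The numbers
$$a_k=\omega(2^{1-2^k}),\qquad k\geq0,$$
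will be the approximate sizes of the small singular values. They decrease, with $a_0=1$ and $a_k\geq2^{-R2^k}$.

\begin{Proposition}\label{Prop:data}
There are open sets $W_k\supset U_k$ and finite families $\cD_k$ of continuous functions $X\to[0,1]$ vanishing off $W_k$, for $k\geq1$, with the following properties. Here $W_0=X$ and $\ell(x)=\sup\{k:x\in W_k\}$.
\begin{enumerate}
\item[{\rm(D1)}] $W_k$ is $2^k$-sparse, $\overline{W_{k+1}}\subset W_k$, and some $\theta_k\in\cD_k$ equals $1$ on $W_{k+1}$.
\item[{\rm(D2)}] For every $x$ and $k$, $\ \prod_{0\leq t<2^k}a_{\min\{k,\ell(T^tx)\}}\geq2^{-C2^k}$.
\item[{\rm(D3)}] If $x\neq y$, then $\{\beta(T^tx),\beta(T^ty)\}=\{0,1\}$ for some $t$ and some $\beta\in\bigcup_k\cD_k$.
\item[{\rm(D4)}] $\#\cD_k\leq C2^k$, and for each $x$ at most $D$ entries of $\cD_k$ with $|t|\leq K^{k+3}$ are not integers.
\item[{\rm(D5)}] $\bigcup_{j\leq k}\cD_j$ has at most $2^{C2^k}$ patterns on $[-2^k,2^k]$.
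\end{enumerate}
\end{Proposition}
\begin{proof}
We call $k$ the \emph{level} of the functions in $\cD_k$. The construction proceeds in batches $i=0,1,\dots$. Batch $i$ occupies the levels $j_i\leq k\leq k_i$, where $k_i=\lfloor\log K^{j_i}\rfloor$. Put $n_i=L_{j_i}$.

Once all levels up to $k_{i-1}$ have been constructed, choose $j_i$ so that:
\begin{enumerate}
\item[(a)] Lemma \ref{Lem:cover} applies to $i$ and $L=n_i$;
\item[(b)] $M_i\leq2^{-i}K^{j_i}$ in case (I), and $-\log\omega(2^{-K^{j_i}})\leq2^{-i}K^{j_i}$ in case (II);
\item[(c)] if $i\geq1$, then $j_i>k_{i-1}+1$ and $2^{j_i}\geq2^in_{i-1}$;
\item[(d)] if $i\geq1$ and $n\geq2^{j_i}$, then $X$ is covered by $2^{(2h_{\rm top}(T)+1)n}$ sets on which every $\beta\circ T^t$, with $\beta$ of level at most $k_{i-1}$ and $|t|\leq n$, oscillates by less than $1$.
\end{enumerate}
In case (II), condition (b) holds for arbitrarily large $j_i$. Indeed $-p^{-1}\log\omega(2^{-p})$ has lower limit $0$ as $p\to\infty$, and by monotonicity of $\omega$ the same is true along the powers of $K$. All other conditions hold for every large $j_i$.

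\smallskip\noindent\emph{Construction of a batch.}
Write $j=j_i$ and $A=2KHC_0$. Take the cover $(O_n)$ of Lemma \ref{Lem:cover} and the associated sets $X_p^e$ of Lemma \ref{Lem:hash}. Note that $H\log(2m)\leq A2^{k_i}$. Let $F_j\subset U_j$ be a compact neighborhood of $E_j$, and let $G_j=U_j$. For $j<k\leq k_i$ put
$$F_k=F_j\cap\bigcup\big\{\overline{O_n}:H\log(2n)>A2^{k-1}\big\},$$
and choose open sets $G_k\supset F_k$ with $\overline{G_k}\subset G_{k-1}$. In case (I), by \eqref{eq:Gamma}, we may assume that $H\Gamma_i>A2^{k-1}$ on $G_k$ for $k>j$.

Put $W_k=U_k\cup G_k$ at the levels of the batch, and $W_k=U_k$ at levels outside all batches. Every $\cD_k$ contains a function $\overline{W_{k+1}}\prec\theta_k\prec W_k$. The batch contributes in addition:
\begin{itemize}
\item one function $E_j\prec\beta_0\prec\operatorname{int}F_j$, of level $j$;
\item for each $1\leq p\leq A2^{k_i}$, a function $X_p^1\cap F_k\prec\beta_p\prec G_k\setminus X_p^0$, whose level $k$ is the least $k\geq j$ with $p\leq A2^k$.
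\end{itemize}
Finally, replace each new $\cD_k$ by a $(0,K^{k+3})$-rounding. This gives (D4). Property (D1) holds because $W_k\subset U_j$ and $2^k\leq K^j$ inside a batch.

\smallskip\noindent\emph{Proof of {\rm(D3)}.}
Choose $i$ with $\sup_t\dist(T^tx,T^ty)\in(\varepsilon_{i+1},\varepsilon_i]$. After applying a power of $T$, we have $x\in E_j$ and $\varepsilon_{i+1}<\dist_{n_i}(x,y)\leq\varepsilon_i$. If $y\notin F_j$, use $\beta_0$. Otherwise both points lie in $F_j$. After exchanging them if necessary, Lemma \ref{Lem:hash} gives $x\in O_n\cap X_p^1$ and $y\in X_p^0$ with $p\leq H\log(2n)$. Then $x\in F_k$ for the level $k$ of $\beta_p$, so $\beta_p(x)=1$ and $\beta_p(y)=0$.

\smallskip\noindent\emph{Proof of {\rm(D5)}.}
Let $n=2^k$. By \eqref{eq:count}, the levels outside all batches contribute at most $\sum_{h\leq k}Ch(1+n/K^h)\leq Cn$ to the logarithm of the number of patterns. Let $i$ be the last batch with $j_i\leq k$, if there is one. It has at most $C\min\{n,K^{j_i}\}$ functions of level at most $k$, all vanishing off $U_{j_i}$. So it contributes at most $Cn$, again by \eqref{eq:count}.

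For the levels up to $k_{i-1}$, the pattern is determined by a member of the cover in (d) and the set of non-integer entries. By (D4), the logarithm of the number of such sets is at most $\sum_{h\leq k}Ch(1+n/K^h)\leq Cn$.

\smallskip\noindent\emph{Proof of {\rm(D2)}.}
Let $n=2^k$. A time $t\in[0,n)$ with $h=\min\{k,\ell(T^tx)\}\geq1$ has cost $-\log a_h\leq R2^h$. We must bound the total cost by $Cn$. The times with $T^tx\in U_h$ cost at most $\sum_{h\leq k}R2^h(1+n/K^h)\leq Cn$.

Every other such time has $T^tx\in G_h\subset U_{j_i}$ for a batch $i$ with $j_i<h\leq k_i$. The last batch with $j_i<k$ costs at most $(1+n/K^{j_i})R\min\{n,K^{j_i}\}\leq2Rn$. For each earlier batch $n_i\leq n$ by (c), so there are at most $2n/K^{j_i}$ visits to $U_{j_i}$. In case (II), condition (b) bounds their cost by $2^{1-i}n$, and we are done.

In case (I) such a visit costs at most $C\Gamma_i(T^tx)$. The terms $M_i$ contribute at most $Cn$ in total, by (b). The intervals $[t,t+n_i)$ that start at these visits split into $K$ families of disjoint intervals. Take the family on which the sum of $f_{i-2}(x,\cdot)-f_{i+5}(x,\cdot)$ is largest. Complete it to a partition $\cT_i$ of $[0,2n)$ into at most $7n/n_i$ intervals of length at most $n_i$, and put $\Phi_i(s)=\sum_{I\in\cT_i}f_s(x,I)$. Since $f_{i-2}\geq f_{i+5}$, the remaining cost is at most
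\begin{equation}\label{eq:tele}
C\sum_i\big(\Phi_i(i-2)-\Phi_i(i+5)\big).
\end{equation}
For $i\geq7$, each member of $\cT_i$ is a union of members of $\cT_{i-7}$ and at most $2n_{i-7}$ further points. Subadditivity and (c) give
$$\Phi_i(i-2)\leq\Phi_{i-7}\big((i-7)+5\big)+C2^{-i}n.$$
As $0\leq\Phi_i\leq2n\log\#\cA$, the sum \eqref{eq:tele} telescopes to at most $Cn$.
\end{proof}

\subsection{Recording small differences}

We now add functions that turn a small difference in an earlier function into a difference of size one. Fix an integer $Q\geq4$ such that
\begin{equation}\label{eq:Q}
2^{2^k-Q2^{k-1}}\leq\tfrac12(2L_k)^{-2K}\qquad\text{for all }k\geq1.
\end{equation}
Put $q_k=Q2^k$ and $\delta_k=2^{-q_k-1}$.

\begin{Proposition}\label{Prop:memory}
There are families $\cB_k$ of at most $C^k$ continuous functions $X\to[0,1]$ vanishing off $W_k$, for which {\rm(D1)} and {\rm(D3)} hold with $\cB_k$ in place of $\cD_k$. For $k\geq2$ and $1\leq\tau\leq L_k$ there are subfamilies $\cM_{k,\tau}\subset\cB_k$, and the following hold.
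\begin{enumerate}
\item[{\rm(B1)}] If $\gamma\in\cM_{k,\tau}$, then $\gamma\circ T^{-\tau}\in\cB_k$, and both functions vanish off $U_k$.
\item[{\rm(B2)}] Let $x,T^\tau x\in E_k$ and $y\in X$. Suppose that $\delta_k\leq|\beta(T^sx)-\beta(T^sy)|\leq\delta_{k-1}$ for some $\beta$ of level less than $k$ and some $|s|\leq3L_k$. Then $\gamma(x)=1$ and $\gamma(y)=0$ for some $\gamma\in\cM_{k,\tau}$.
\item[{\rm(B3)}] For every $k$, there is a partition of $X$ into at most $2^{C2^k}$ sets on which $\beta\circ T^t$ oscillates by at most $2^{-2^k}$ in the following cases, where $j\leq k$: if $\beta\in\cB_j$ and $|t|\leq2^k$, and if $\beta\in\cM_{j,\tau}$ and $|t|\leq L_j$.
\end{enumerate}
\end{Proposition}
\begin{proof}
The family $\cB_k$ consists of modifications of the functions in $\cD_k$, the families $\cM_{k,\tau}$, and the \emph{copies} $\gamma\circ T^{-\tau}$. A copy is updated whenever its original is modified. Stage $k$ of the construction has two steps.
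\begin{enumerate}
\item[(1)] Apply a joint $(q_k,2K^{k+3})$-rounding to all functions of level less than $k$, other than copies.
\item[(2)] Introduce $\cD_k$. If $k\geq2$, introduce the families $\cM_{k,\tau}$ described below, apply a joint $(0,2K^{k+3})$-rounding to these families, and introduce their copies.
\end{enumerate}
An entry is \emph{$k$-exceptional} if, at the end of stage $k$, either it has level $k$ and is not an integer, or it has lower level and is not in $2^{-q_k}\ZZ$. For each $x$, at most $5D$ entries with $|t|\leq K^{k+3}$ are $k$-exceptional. The other entries of level at most $k$ never change again.

After stage $k$, each value stays in one dyadic interval of length $2^{-q_{k+1}}$. So all functions converge uniformly, and we let $\cB_k$ consist of the limits. The values $0$ and $1$ are never changed, so (D1) and (D3) persist.

We describe $\cM_{k,\tau}$. After step (1), send $x$ to the vector of its entries of level less than $k$ with $|t|\leq3L_k$, reduced modulo $2\delta_{k-1}=2^{-q_{k-1}}$. This is a continuous map to a torus. Since $3L_k\leq K^{k+2}$, at most $5D$ coordinates are nonzero at each point. Let $N_k$ be the number of functions of level less than $k$. The image is covered by at most
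$$\big(7L_kN_k2^{q_k+3}\big)^{5D}$$
open balls of radius $\delta_k/4$ in the maximum metric. Apply Lemma \ref{Lem:hash} to their preimages. Only indices $p\leq C(2^k+\log N_k)$ are needed. For each of them, put in $\cM_{k,\tau}$ a function
$$X_p^1\cap E_k\cap T^{-\tau}E_k\ \prec\ \gamma\ \prec\ (U_k\cap T^{-\tau}U_k)\setminus X_p^0.$$
Then (B1) holds. Also $N_{k+1}\leq N_k+CL_k(2^k+\log N_k)$. By induction $N_k\leq C^k$, and so $\#\cM_{k,\tau}\leq C2^k$.

If $x$ and $y$ lie in a common preimage, each final difference $\beta(T^sx)-\beta(T^sy)$ considered in (B2) is within $\delta_k/2+2\cdot2^{-q_{k+1}}<\delta_k$ of $2\delta_{k-1}\ZZ$. Its absolute value is then outside $[\delta_k,\delta_{k-1}]$. So Lemma \ref{Lem:hash} gives (B2).

For (B3), partition $X$ according to the following records.
\begin{itemize}
\item The pattern of the entries named in (B3), each function being taken at the end of the stage that introduced it.
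\item For each $j\leq k$, the $j$-exceptional entries with $|t|\leq2^k+L_j$, together with the integer parts of $2^{q_{j+1}}$ times their final values.
\end{itemize}
At a single time, at most $2K$ values of $\tau$ give a nonzero member of $\cM_{j,\tau}$ or a nonzero copy, since $U_j$ is $K^j$-sparse. These functions therefore have at most $2^{C2^j}$ patterns at a single time. By (D5), \eqref{eq:count} and the bound on exceptional entries, the logarithm of the number of records is at most
$$C2^k+\sum_{j\leq k}C2^j(1+2^k/K^j)\leq C2^k.$$

Consider an entry of level $h$ named in (B3). If it is not $h$-exceptional, its value is $0$ or $1$ and is given by the first record. Otherwise let $j\leq k$ be the largest index for which it is $j$-exceptional. If $j<k$, its final value lies in $2^{-q_{j+1}}\ZZ$ and is recorded exactly. If $j=k$, it is recorded up to $2^{-q_{k+1}}$.
\end{proof}

From now on $\theta_k$ denotes the modified function in $\cB_k$.

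\section{An orbit operator with prescribed small singular values}\label{SEC:4}

Fix the constants
$$B=Q+3,\quad\chi=\frac1{24B(R+1)},\quad\kappa=\frac1{100},\quad\lambda=\kappa^{1/\chi},\quad\mu=\min\Big\{\frac\lambda{100},\,2^{-4B}\Big\},$$
and define
\begin{equation}\label{eq:rho}
\rho(x,y)=\sup\big\{2^{-2^k}\lambda^{|t|}\,|\beta(T^tx)-\beta(T^ty)|:\ k\geq1,\ \beta\in\cB_k,\ t\in\ZZ\big\}.
\end{equation}
By (D3) this is a metric. It is continuous, so it induces the topology of $X$. For $g:X\to\CC$ put $\|g\|=\sup|g|+\operatorname{Lip}_\rho(g)$. This norm is submultiplicative, and
$$\|g\circ T^{\pm1}\|\leq\lambda^{-1}\|g\|,\qquad\|\beta\|\leq2^{2^k+1}\quad(\beta\in\cB_k).$$
Define the continuous function
$$a=1-\sum_{k\geq1}(a_{k-1}-a_k)\theta_k.$$
By (D1), $0\leq a\leq a_{k-1}$ on $W_k$, and $a(x)\geq a_{\ell(x)}$ whenever $\ell(x)<\infty$.

The next proposition gives a Schr\"odinger operator with a localized approximate null vector at every visit to $W_k$. Tuning a potential to place eigenvalues is familiar from inverse spectral constructions such as Craig's \cite{Cra83}.

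\begin{Proposition}\label{Prop:op}
There are $\eta>0$ and real $\rho$-Lipschitz functions $S$ and $\psi_{k,s}$, for $k\geq1$ and $|s|<2^{k-1}$, with $\psi_{k,0}=1$ and $\|\psi_{k,s}\|\leq\mu^{|s|}$, such that the operators
$$\cL u=(a+S)u-\eta(u\circ T+u\circ T^{-1}),\qquad\Psi_kd=\sum_s(\psi_{k,s}\,d)\circ T^{-s}$$
satisfy
$$\|\cL\Psi_kd-ad\|\leq\mu^{2^{k-1}}\|d\|$$
for every $\rho$-Lipschitz function $d$ vanishing off $W_k$.
\end{Proposition}
\begin{proof}
\emph{Definition of $S$.}
For $n\geq1$ let $h(n)$ be the integer with $2^{h(n)-1}\leq n<2^{h(n)}$. Let $a^{[n]}$ be defined like $a$, with the sum restricted to $k\leq h(n)$. Put $b=2^{-1-2C}$, with $C$ from (D2).

Given a real function $S$ with $\|S\|\leq1$ and a number $0<\eta\leq1$, let $P_n^\pm(x)$ be the determinant of the tridiagonal matrix with diagonal entries $(a^{[n]}+S)(T^{\pm s}x)$, $1\leq s\leq n$, and off-diagonal entries $-\eta$. Put $P_0^\pm=1$ and $Y_n^\pm=1/\max\{P_n^\pm,b^n\}$. Consider the equation
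\begin{equation}\label{eq:S}
S=\sum_\pm\sum_{n\geq1}\eta^{2n}\,\theta_{h(n)}\,Y_n^\pm Y_{n-1}^\pm.
\end{equation}
The determinants and their partial derivatives in the diagonal entries are bounded by $3^n$. Hence there is $M\geq1$, independent of $\eta$ and $S$, such that $\|P_n^\pm\|$, $\|Y_n^\pm\|$ and $\|\theta_{h(n)}\|$ are at most $M^n$, and $S\mapsto Y_n^\pm$ is $M^n$-Lipschitz for the supremum norm. For small $\eta$, the right side of \eqref{eq:S} maps the ball $\|S\|\leq1$ to itself and contracts the supremum norm, for which the ball is complete. Let $S$ be the fixed point and put $V=a+S$.

\smallskip\noindent\emph{A lower bound for determinants.}
Fix $x$ and write $\ell_t=\ell(T^tx)$. For a finite interval $I$, let $P_I$ be the tridiagonal determinant with diagonal $V(T^tx)$, $t\in I$, and off-diagonal entries $-\eta$. We claim that, if $\ell_t$ is finite on $I$,
\begin{equation}\label{eq:det}
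P_I\geq\prod_{t\in I}\frac{a_{\ell_t}}2.
\end{equation}
Call the interval $\pm[1,n]$ \emph{good} if $\ell_t\leq h(n)$ on it. In that case $P_{\pm[1,n]}=P_n^\pm(x)$, and by (D2) the right side of \eqref{eq:det} is at least $b^n$. If $x\in W_k$, then $\pm[1,n]$ is good for every $n<2^k$, because $W_{h(n)}$ contains $x$ and is $2^{h(n)}$-sparse.

We prove \eqref{eq:det} by induction on $|I|$, for all $x$ at once. After a translation, $I=[-n_-,n_+]$ and $k=\ell_0$ is the maximum of $\ell_t$ on $I$. Every $\pm[1,n]\subset I$ is good: we have just seen this for $n<2^k$, and otherwise $h(n)\geq k$. By induction, $Y_n^\pm(x)=1/P_{\pm[1,n]}$ for $n\leq n_\pm$.
Expand $P_I$ along row $0$ and use the identity $P_{[2,n]}P_{[1,n-1]}-P_{[2,n-1]}P_{[1,n]}=\eta^{2n-2}$, $n\geq2$, and its mirror image. This gives
$$\frac{P_I}{P_{[-n_-,-1]}P_{[1,n_+]}}=V(x)-\sum_\pm\sum_{n=1}^{n_\pm}\eta^{2n}Y_n^\pm(x)Y_{n-1}^\pm(x).$$
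For $n<2^{k-1}$ we have $\theta_{h(n)}(x)=1$, so these terms cancel against \eqref{eq:S}. The other terms of \eqref{eq:S} are nonnegative. Since $a_k\geq2^{-2Rn}$ for $n\geq2^{k-1}$, the quotient is at least
$$a_k-2\sum_{n\geq2^{k-1}}(\eta/b)^{2n}\geq a_k\Big(1-2\sum_{n\geq1}(2^R\eta/b)^{2n}\Big)\geq\frac{a_k}2$$
for small $\eta$. This proves \eqref{eq:det}.

\smallskip\noindent\emph{The approximate null vectors.}
Put $w=2^{k-1}-1$ and
$$\psi_{k,\pm s}=P_{s-1}^\pm\sum_{n=s}^w\eta^{2n-s}Y_n^\pm Y_{n-1}^\pm\qquad(1\leq s\leq w).$$
Set $\psi_{k,0}=1$, and $\psi_{k,s}=0$ for $|s|>w$. For small $\eta$ and $s\neq0$ we have $\|\psi_{k,s}\|\leq2(\eta M^3)^{|s|}\leq\mu^{|s|}$.

Let $x\in W_k$ and $\psi(s)=\psi_{k,s}(x)$. By \eqref{eq:det}, $Y_n^\pm(x)=1/P_{\pm[1,n]}$ for $n\leq w$. The sequence given by $\phi(0)=0$ and $\phi(s)=\eta^{1-s}P_{[1,s-1]}$ solves
$$V(T^sx)\phi(s)=\eta\big(\phi(s-1)+\phi(s+1)\big),\qquad1\leq s\leq w.$$
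By the definition of $\psi$, we have $\psi(s)\phi(s+1)-\psi(s+1)\phi(s)=1$ for $0\leq s\leq w$. So $\psi$ solves the same equation, and by symmetry it does so for $-w\leq s\leq-1$. Moreover, on $W_k$ the function $\eta(\psi_{k,1}+\psi_{k,-1})$ is the part of \eqref{eq:S} with $n\leq w$. Therefore
$$\cL\Psi_kd-ad=d\sum_\pm\sum_{n>w}\eta^{2n}\theta_{h(n)}Y_n^\pm Y_{n-1}^\pm-\eta\sum_\pm(\psi_{k,\pm w}\,d)\circ T^{\mp(w+1)}.$$
The norm of the right side is at most $\big(4(\eta^2M^3)^{w+1}+4(\eta M^3/\lambda)^{w+1}\big)\|d\|$. For small $\eta$ this is at most $\mu^{w+1}\|d\|$, for all $k$.
\end{proof}

\section{Proof of Theorem \ref{Thm:C}}\label{SEC:5}

For a pair of points $x,y$ and a function $g$, we write $\Delta g(t)=g(T^tx)-g(T^ty)$ and $\Delta g=\Delta g(0)$.

\subsection{Solutions that separate a given pair}

Put $e(v)=e^{2\pi iv}$, $\zeta_0=e(\sqrt2)$ and $\cZ=\{\kappa,\kappa^{-1}\}\cup\{\zeta_0^h:0\leq h<2K\}$. We define a family of \emph{tests of level $k$}. Each is a triple $(\zeta,d,z)$, where $\zeta\in\cZ$, the function $d$ vanishes off $W_k$, the function $z$ is continuous, and
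\begin{equation}\label{eq:test}
z\circ T-\zeta z=\Psi_kd.
\end{equation}

\smallskip\noindent\emph{Hyperbolic tests.}
For $\beta\in\cB_k$ and an integer $-1\leq l\leq q_k$, let $d=e(2^l\beta)-1$ and $u=\Psi_kd$. We take both
$$\zeta=\kappa^{-1},\quad z=-\sum_{s\geq0}\kappa^{s+1}u\circ T^s\qquad\text{and}\qquad\zeta=\kappa,\quad z=\sum_{s\geq1}\kappa^{s-1}u\circ T^{-s}.$$

\smallskip\noindent\emph{Neutral tests.}
For $\gamma\in\cM_{k,\tau}$ and $\zeta=\zeta_0^h\in\cZ$, let
$$d_0=\gamma-\zeta^\tau\gamma\circ T^{-\tau},\qquad z_0=\sum_{s=1}^\tau\zeta^{s-1}\gamma\circ T^{-s}.$$
Then $z_0\circ T-\zeta z_0=d_0$. By (B1), $\|d_0\|\leq2^{2^k+2}$, and at most $K$ terms of $z_0$ are nonzero at any point.

The same identity shows that, for any $g$ and $s\in\ZZ$, the function $g\circ T^{-s}-\zeta^{-s}g$ has the form $g'\circ T-\zeta g'$ with $\|g'\|\leq|s|\lambda^{-|s|}\|g\|$ and $\sup|g'|\leq|s|\sup|g|$. Put $\nu=\sum_s\zeta^{-s}\psi_{k,s}$, so that $\|\nu-1\|\leq1/2$, and put $d=d_0/\nu$. Applying the last remark to each $g=\psi_{k,s}d$, we get
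$$\Psi_kd=d_0+z_1\circ T-\zeta z_1,\qquad\|z_1\|\leq\|d\|/40\leq2^{2^k},\qquad\sup|z_1|\leq1.$$
We take $z=z_0+z_1$.

\smallskip
There are at most $C^k$ tests of level $k$, and all of them satisfy
\begin{equation}\label{eq:testbounds}
\sup|d|\leq4,\qquad\|d\|\leq2^{B2^k},\qquad\sup|z|\leq C.
\end{equation}

\begin{Lemma}\label{Lem:see}
For all $x\neq y$ there is a test, of some level $k$, with $2^{-\chi2^k}|\Delta z|\geq c\,\rho(x,y)^{2\chi}$.
\end{Lemma}
\begin{proof}
Let the supremum $\rho=\rho(x,y)$ in \eqref{eq:rho} be attained at $\beta\in\cB_j$ and the time $t$. Put $\delta=|\Delta\beta(t)|$.

\smallskip\noindent\emph{Case 1: $\delta\geq\delta_j$.}
Take $k=j$ and the hyperbolic tests given by $\beta$ and the integer $l$ with $2^l\delta\in(1/4,1/2]$. Then $|\Delta d(t)|\geq\sqrt2$. Put $p(s)=\min\{1,\lambda^{|t|-|s|}\}$. The maximality of $(\beta,t)$ gives
$$|\Delta d(s)|\leq4p(s),\qquad\rho(T^sx,T^sy)\leq p(s).$$
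Since $p(s-s')\leq\lambda^{-|s'|}p(s)$ and $\|\psi_{k,s'}\|\leq\mu^{|s'|}$, it follows that
$$|\Delta u(s)-\Delta d(s)|\leq6p(s)\sum_{s'\neq0}(\mu/\lambda)^{|s'|}\leq p(s)/4.$$
Hence $|\Delta u(t)|\geq1$, and $|\Delta u(s)|\leq5p(s)$ for all $s$. Use the series for $z$ that contains the time $t$. Relative to the term at $t$, the other terms of $\Delta z$ add up to at most $5\sum_{n\geq1}(\kappa^n+(\lambda/\kappa)^n)<1/2$. Therefore
$$2^{-\chi2^k}|\Delta z|\geq\tfrac\kappa2\,2^{-\chi2^k}\kappa^{|t|}\geq\tfrac\kappa2\,\rho^\chi.$$

\smallskip\noindent\emph{Case 2: $\delta<\delta_j$.}
Take $k>j$ with $\delta_k\leq\delta\leq\delta_{k-1}$. We first show that $|t|\leq2L_k$. Otherwise $x$ visits $E_k$ at a time $t'$ with $|t-t'|\leq2L_k$ and $|t'|\leq|t|-L_k$. By (B2), applied at this visit with its return time, some $\gamma\in\cB_k$ has $\Delta\gamma(t')=1$. Then $\rho\geq2^{-2^k}\lambda^{|t|-L_k}>\lambda^{|t|}\geq\rho$, a contradiction.

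Let $-s_0<0\leq\tau-s_0$ be consecutive visits of $x$ to $E_k$. Since $|t+s_0|\leq3L_k$, property (B2) gives $\gamma\in\cM_{k,\tau}$ with $\Delta\gamma(-s_0)=1$. For the neutral test given by $\gamma$ and $\zeta_0^h$,
$$\Delta z_0=\sum_{s\in J}\Delta\gamma(-s)\,(\zeta_0^{s-1})^h,\qquad s_0\in J\subset[1,\tau],\quad\#J\leq2K,$$
where $J$ does not depend on $h$. The polynomial $\prod_{s\in J\setminus\{s_0\}}(v-\zeta_0^{s-1})$ has degree less than $2K$, and the absolute values of its coefficients add up to at most $2^{2K}$. Combining the displayed sums with these coefficients gives its value at $v=\zeta_0^{s_0-1}$. This value has modulus at least $L_k^{-2K}$, because $|\zeta_0^n-1|\geq1/n$ for $n\geq1$. So $|\Delta z_0|\geq(2L_k)^{-2K}$ for some $h$.

On the other hand $\rho\leq\delta_{k-1}$, so $|\Delta z_1|\leq\frac12(2L_k)^{-2K}$ by \eqref{eq:Q}. Thus $|\Delta z|\geq\frac12(2L_k)^{-2K}\geq c2^{-\chi2^k}$. As $\rho\leq2^{-2^k}$, the lemma follows.
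\end{proof}

\begin{Lemma}\label{Lem:box}
The space $X$ has finite upper box dimension for the metric
$$\rho'(x,y)=\rho(x,y)+\sum_{k\geq1}2^{-\chi2^k}\sum_{\text{\rm tests of level }k}|\Delta z|.$$
\end{Lemma}
\begin{proof}
Let $x,y$ lie in one member of the partition (B3) with index $n$. Then $\rho=\rho(x,y)\leq2^{-2^n}$. Consider a level $k$ with $B2^k\leq2^{n-1}$. For a hyperbolic test,
$$|\Delta u(s)|\leq C\min\{1,2^{B2^k}\lambda^{-|s|}\rho\}\leq C\big(2^{-2^{n-1}}\lambda^{-|s|}\big)^{\chi/2}=C2^{-\chi2^{n-2}}\kappa^{-|s|/2},$$
so $|\Delta z|\leq C2^{-\chi2^{n-2}}$. For a neutral test, $|\Delta z_0|\leq2K2^{-2^n}$ by (B3), and $|\Delta z_1|\leq2^{-2^{n-1}}$. The remaining levels contribute at most $\sum_{B2^k>2^{n-1}}C^k2^{-\chi2^k}$ to $\rho'$. So $X$ is covered by $2^{C2^n}$ sets of $\rho'$-diameter at most $C2^{-c2^n}$, for every $n$.
\end{proof}

\subsection{Finitely many solutions that separate all pairs}

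We use random linear combinations, as in the embedding theorem of Hunt-Kaloshin \cite{HK99}. Let $N$ be a large integer and $m=N\#\cZ$. Equip $\CC^m$ with the maximum norm. For $\zeta\in\cZ$ and $1\leq i\leq N$, put
$$Z_{\zeta,i}=\sum_{k\geq1}2^{-\chi2^k}\sum\xi\,z.$$
The inner sum is over the tests of level $k$ with multiplier $\zeta$. The coefficients $\xi$, one for each test and each $i$, are independent and uniform in $[-1,1]$. This defines a continuous map $Z:X\to\CC^m$ with $|\Delta Z|\leq\rho'$.

By Lemma \ref{Lem:box}, there is a $2^{-n-2}$-net for $\rho'$ with at most $2^{Cn}$ points, where $C$ does not depend on $N$. For two net points with $\rho\geq2^{-n-1}$, Lemma \ref{Lem:see} gives
$$\mathbb P\big(|\Delta Z|\leq2^{-3\chi n}\big)\leq(C2^{-\chi n})^N.$$
For large $N$, the sum of these probabilities over all $n$ and all such pairs is finite. By the Borel-Cantelli lemma we can fix coefficients for which none of these events occurs when $n$ is large. For those $n$, every pair in $X$ with $\rho\geq2^{-n}$ satisfies $|\Delta Z|\geq2^{-3\chi n}-2^{-n-1}$. Hence
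\begin{equation}\label{eq:reverse}
|Z(x)-Z(y)|\geq c\,\rho(x,y)^{3\chi}\qquad\text{for all }x,y\in X.
\end{equation}

Let $d_k:X\to\CC^m$ be the same weighted combination of the functions $d$ from the tests of level $k$. It vanishes off $W_k$. By \eqref{eq:testbounds}, $\|d_k\|\leq C2^{B2^k}$ and $\sum_k\sup|d_k|<\infty$. From now on put
$$d=\sum_kd_k,\qquad u=\sum_k\Psi_kd_k,$$
and let $\Lambda$ be the diagonal matrix of the multipliers $\zeta$. Then $|\det\Lambda|=1$. By \eqref{eq:test}, Proposition \ref{Prop:op} and the inequality $\mu\leq2^{-4B}$,
\begin{equation}\label{eq:system}
Z\circ T=\Lambda Z+u,\qquad\cL u=ad+g,\qquad\|g\|<\infty.
\end{equation}

\subsection{Extension to a smooth map}

Put $G_0=u\circ T+u\circ T^{-1}$ and recall that $V=a+S$.

\begin{Lemma}\label{Lem:Whitney}
For $x,y\in X$, let $r$ be the distance between $(u(x),Z(x))$ and $(u(y),Z(y))$. Then
$$|\Delta V|\leq C\omega(r),\qquad|\eta\,\Delta G_0-V(x)\,\Delta u|\leq Cr\,\omega(r).$$
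\end{Lemma}
\begin{proof}
By \eqref{eq:reverse} we may assume that $\rho=\rho(x,y)$ is small and positive. Choose $k$ with $2^{-4B2^k}<\rho\leq2^{-2B2^k}$. By \eqref{eq:reverse} and the choice of $\chi$, we have $\rho^{1/2}\leq Cr^{R+1}$ and $r\geq c2^{-2^{k-1}}$. Consequently
\begin{equation}\label{eq:scales}
\rho^{1/2}\leq Cr\,\omega(r),\qquad a_{k-1}\leq C\omega(r).
\end{equation}
By \eqref{eq:system}, $\eta G_0=a(u-d)+Su-g$. Therefore
$$\eta\,\Delta G_0-V(x)\Delta u=\Delta a\cdot(u-d)(y)-a(x)\,\Delta d+\Delta S\cdot u(y)-\Delta g.$$
Both $\Delta S$ and $\Delta g$ are $O(\rho)$. It remains to estimate $\Delta a$ and the first two terms on the right.

Suppose that neither point lies in $W_{k+1}$. Then only the levels up to $k$ contribute to $a$ and $d$ at $x$ and $y$. So $|\Delta a|+|\Delta d|\leq C2^{B2^k}\rho\leq C\rho^{1/2}$, which suffices.

Otherwise $\theta_k=1$ at one of the points. As $|\Delta\theta_k|\leq2^{2^k}\rho<1$, both points lie in $W_k$, where $0\leq a\leq a_{k-1}$. At a point $x'\in W_k$, the value $(u-d)(x')$ is the sum of the terms $(\psi_{i,s}d_i)(T^{-s}x')$ with $0<|s|<2^{i-1}$. Such a term vanishes unless $|s|>2^{\min\{i,k\}}$, by the sparseness of $W_{\min\{i,k\}}$. This forces $i>k$ and $|s|>2^k$. Hence $|u-d|\leq C\mu^{2^k}\leq C\rho$ on $W_k$, and so $|\Delta d|\leq r+C\rho$. The two terms are then bounded by $a_{k-1}r+C\rho$, and $|\Delta a|\leq a_{k-1}$. We conclude by \eqref{eq:scales}.
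\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:C}]
The map $x\mapsto(u(x),Z(x))$ is injective by \eqref{eq:reverse}. At the image of $x$, prescribe the jet of the affine map
$$(u',z')\longmapsto G_0(x)+\eta^{-1}V(x)\big(u'-u(x)\big).$$
By Lemma \ref{Lem:Whitney}, the jets at two points at distance $r$ differ there by $O(r\omega(r))$ in order zero and by $O(\omega(r))$ in order one. They agree in all higher orders. In case (I) these estimates imply the hypotheses of Whitney's $\cC^R$ extension theorem \cite{Whi34}. In case (II) they are the hypotheses of its $\cC^{1,\omega}$ version \cite{Gla58}.

So there is $G:\CC^{2m}\to\CC^m$ of the required class with $G(u(x),Z(x))=G_0(x)$ for all $x$. By \eqref{eq:system} and the definition of $G_0$, the continuous injection $\iota=(u\circ T^{-1},u,Z)$ satisfies $\iota\circ T=F\circ\iota$.
\end{proof}

\section{Proof of Theorem \ref{Thm:D}}\label{SEC:6}

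We remove all other recurrence by a drift in one extra coordinate, a device used in \cite{LT26}.

\begin{proof}[Proof of Theorem \ref{Thm:D}]
The proof of Theorems \ref{Thm:A} and \ref{Thm:B} gives an embedding $\iota$ in a diffeomorphism $f$ of an open $n$-ball $\mathbb B$ with compact support. Multiplying each function $g$ in \eqref{eq:shear} by $t\in[0,1]$ gives an isotopy $f_t$ from the identity to $f$. It has compact support and the same regularity as $f$, jointly in $t$ and the point.

Let $h$ be the height function of $S^{n+1}$. Choose a chart $\mathbb B\times(-\frac12,\frac12)$ in which $h$ is the last coordinate, and a smooth function $\varphi:(-\frac12,\frac12)\to[0,1]$ with compact support and $\varphi(0)=1$. Let $F_1(y,s)=(f_{\varphi(s)}(y),s)$ in the chart, extended by the identity. Put $X'=\iota(X)\times\{0\}$. Let $F_2$ be the time-one map of $\xi\nabla h$, where $\xi\geq0$ is smooth and vanishes exactly on $X'$.

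The diffeomorphism $F_2\circ F_1$ restricts on $X'$ to a copy of $T$. It never decreases $h$, and it strictly increases $h$ at every point outside $X'$ other than the two poles. All such points are wandering.
\end{proof}

\begin{thebibliography}{BKO19}
\small
\bibitem[BCL07]{BCL07} F. B\'eguin, S. Crovisier and F. Le Roux, Construction of curious minimal uniquely ergodic homeomorphisms on manifolds: the Denjoy-Rees technique, \emph{Ann. Sci. \'Ecole Norm. Sup.} 40 (2007).
\bibitem[BC04]{BC04} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} 158 (2004).
\bibitem[BKO19]{BKO19} J. Boro\'nski, J. Kupka and P. Oprocha, All minimal Cantor systems are slow, \emph{Bull. London Math. Soc.} 51 (2019).
\bibitem[BD04]{BD04} M. Boyle and T. Downarowicz, The entropy theory of symbolic extensions, \emph{Invent. Math.} 156 (2004).
\bibitem[BFF02]{BFF02} M. Boyle, D. Fiebig and U. Fiebig, Residual entropy, conditional entropy and subshift covers, \emph{Forum Math.} 14 (2002).
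\bibitem[Bur11]{Bur11} D. Burguet, $\cC^2$ surface diffeomorphisms have symbolic extensions, \emph{Invent. Math.} 186 (2011).
\bibitem[BL21]{BL21} D. Burguet and G. Liao, Symbolic extensions for 3-dimensional diffeomorphisms, \emph{J. Anal. Math.} 145 (2021).
\bibitem[Cra83]{Cra83} W. Craig, Pure point spectrum for discrete almost periodic Schr\"odinger operators, \emph{Comm. Math. Phys.} 88 (1983).
\bibitem[DM09]{DM09} T. Downarowicz and A. Maass, Smooth interval maps have symbolic extensions, \emph{Invent. Math.} 176 (2009).
\bibitem[DN05]{DN05} T. Downarowicz and S. Newhouse, Symbolic extensions and smooth dynamical systems, \emph{Invent. Math.} 160 (2005).
\bibitem[Gla58]{Gla58} G. Glaeser, \'Etude de quelques alg\`ebres tayloriennes, \emph{J. Anal. Math.} 6 (1958).
\bibitem[Gut15]{Gut15} Y. Gutman, Mean dimension and Jaworski-type theorems, \emph{Proc. London Math. Soc.} 111 (2015).
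\bibitem[HK99]{HK99} B. Hunt and V. Kaloshin, Regularity of embeddings of infinite-dimensional fractal sets into finite-dimensional spaces, \emph{Nonlinearity} 12 (1999).
\bibitem[HW41]{HW41} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.
\bibitem[Kat80]{Kat80} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem[KS64]{KS64} W. Kautz and R. Singleton, Nonrandom binary superimposed codes, \emph{IEEE Trans. Inform. Theory} 10 (1964).
\bibitem[Kul95]{Kul95} J. Kulesza, Zero-dimensional covers of finite dimensional dynamical systems, \emph{Ergodic Theory Dynam. Systems} 15 (1995).
\bibitem[Kus65]{Kus65} A. Kushnirenko, An upper bound for the entropy of a classical dynamical system, \emph{Dokl. Akad. Nauk SSSR} 161 (1965).
\bibitem[LT26]{LT26} W. Lin and X. Tian, Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three, arXiv:2608.15825.
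\bibitem[Lin95]{Lin95} E. Lindenstrauss, Lowering topological entropy, \emph{J. Anal. Math.} 67 (1995).
\bibitem[LY26]{LY26} C. Luo and D. Yang, Symbolic extension of $\cC^{1,\alpha}$ maps in arbitrary dimensions, arXiv:2608.05701.
\bibitem[SS74]{SS74} M. Shub and D. Sullivan, A remark on the Lefschetz fixed point formula for differentiable maps, \emph{Topology} 13 (1974).
\bibitem[Sza15]{Sza15} G. Szab\'o, The Rokhlin dimension of topological $\ZZ^m$-actions, \emph{Proc. London Math. Soc.} 110 (2015).
\bibitem[Whi34]{Whi34} H. Whitney, Analytic extensions of differentiable functions defined in closed sets, \emph{Trans. Amer. Math. Soc.} 36 (1934).
\bibitem[Whi35]{Whi35} H. Whitney, A function not constant on a connected set of critical points, \emph{Duke Math. J.} 1 (1935).
\end{thebibliography}

\end{document}
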